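\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\var}{\operatorname{var}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dto}{\xrightarrow{d}}

\begin{document}

\title[L\'evy flights in periodic billiards]{Stable laws for the position of a particle in a periodic billiard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a billiard particle can perform L\'evy flights in physical time. For every $\alpha\in(1,2)$ we construct a periodic planar table, with finitely many obstacles per cell and finite horizon, whose flow on the torus is ergodic and for which the position $q$ satisfies the following limit law. For any absolutely continuous initial distribution, $n^{-1/\alpha}q(nt)$ converges to a nondegenerate symmetric $\alpha$-stable process in $\R^2$. The mean square displacement is of order $t^{3-\alpha}$. The stable laws known for compact billiards with cusps concern sums over collisions and involve no transport. Here the long flights follow a periodic orbit through a chain of small mirrors, shaped so that its return map is a saddle tangent to the identity to high order.
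\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Anomalous diffusion in Hamiltonian systems is usually explained by L\'evy walks. A chaotic orbit sticks to a regular ballistic motion for a heavy-tailed time, so its position, divided by $t^{1/\alpha}$, should approach a stable law. This picture goes back to numerical work on periodic potentials~\cite{GZR} and is standard in physics~\cite{SZK,ZDK}. Stable laws have been proved for intermittent interval maps~\cite{Gou,MZ} and for dispersing billiards with flat cusps~\cite{JZ,JPZ,MV}. Nicol, Singh and T\"or\"ok~\cite{NST} recently studied how the slow mixing of these billiards (the Joseph effect) competes with the heavy tails of an observable (the Noah effect).

These results on cusps concern the collision map. A long run of collisions in a cusp takes a bounded time and goes nowhere, so it does not produce a flight. For ordinary cusps the flow in fact satisfies the central limit theorem~\cite{BM}.

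In physical time, the limits known for hyperbolic billiards with a compact cell are Gaussian. The scale is $\sqrt t$ for the Lorentz gas with finite horizon~\cite{BS}. It is $\sqrt{t\log t}$ for infinite horizon~\cite{Ble,SV,CD} and for the stadium~\cite{BG}. Stable processes do appear for infinite cusps~\cite{LPZ}, where the table is not compact. The periodic wind-tree model has diffusion exponent $2/3$~\cite{DHL}, by a different mechanism of zero entropy. As far as we know, L\'evy flights have not been established for any periodic billiard, nor for a particle in a periodic potential at fixed energy.

Theorem~\ref{main1} gives such a billiard for every index $\alpha\in(1,2)$. The observable is the position itself, the time is physical time, and the initial distribution is arbitrary as long as it has a density. Theorem~\ref{main2} confirms the L\'evy walk prediction $t^{3-\alpha}$ for the mean square displacement.

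The idea is as follows. Near a neutral orbit of a dispersing billiard, free flight contributes a nondegenerate shear. The return map then resembles the flow of $y^2-|x|^\beta$, whose trapping times have tail index $2\beta/(\beta-2)>2$. We use focusing mirrors to cancel the shear, together with all aberrations up to a given order. This lets us realize a saddle resembling $|y|^\beta-|x|^\beta$, whose index is $\beta/(\beta-2)$. The main task is then to make the whole table hyperbolic and ergodic. To do so we make the mirrors small, and we catch every ray that leaves them in a region filled with much smaller discs.

Several ingredients have precedents. Callis~\cite{Cal} adjusted the jets of a billiard boundary to obtain periodic orbits whose return map is tangent to the identity to high order. Degenerate saddles as a source of intermittency appear in~\cite{Kat,BT}. Defocusing is due to Bunimovich~\cite{Bun}. Our treatment of the induced map combines standard pairs~\cite{CM}, Rychlik's variation estimate~\cite{Ryc}, and matched curves as in~\cite{DL}. The proof of ergodicity is a version of Sinai's count of bad squares (see~\cite{LW}), with the div--curl lemma in place of absolute continuity. The passage from a point process to a stable limit follows~\cite{DR,JPZ}.

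The table is built in Section~\ref{sec:model} and the results are stated in Section~\ref{sec:main}. They are proved in Sections~\ref{sec:passages}--\ref{sec:proofs}. The Appendix contains the mixing arguments for the induced map.

\section{Background}

\subsection{Stable processes}
Let $1<\alpha<2$ and $b_n=n^{1/\alpha}$. Let $\Pi$ be a positive multiple of the measure on $\R^2$ with density $|s|^{-1-\alpha}$ on each coordinate axis. The symmetric pure jump L\'evy process $\cL$ with L\'evy measure $\Pi$ has independent, identically distributed, symmetric $\alpha$-stable coordinates.

\begin{prop}[{\cite{DR}, \cite[\S7.2]{Res}}]\label{DR}
Let $Y_k$ be identically distributed symmetric random vectors. Suppose that $\sum_k\delta_{(k/n,Y_k/b_n)}$ converges to a Poisson process of intensity $dt\times\Pi$, and that for all $t,\lambda>0$
\[
\lim_{\delta\to0}\limsup_{n\to\infty}\mathbb P\Big(\max_{m\le nt}\Big|\sum_{k<m}Y_k\one_{\{|Y_k|\le\delta b_n\}}\Big|>\lambda b_n\Big)=0 .
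\]
Then $b_n^{-1}\sum_{k<nt}Y_k\dto\cL(t)$ in the $J_1$ topology.
\end{prop}

We also use the (strong) $M_1$ topology, which is weaker than $J_1$. In it, two paths are close if their graphs, completed by segments at the jumps, have uniformly close monotone parametrizations~\cite[Ch.~12]{Whi}.

We need the Rademacher--Menshov inequality in the following form \cite[Problem~10.3]{Bil}. If $S_0=0$ and $\|S_l-S_k\|_2^2\le v(l-k)$ for $k\le l\le n$, then for any $m$ integers $k_j\in[0,n]$,
\begin{equation}\label{RM}
\big\|\max_j|S_{k_j}|\big\|_2\le\log_2(4m)\sqrt{vn}.
\end{equation}

\subsection{Lines and Jacobi fields}
Let $e=(\cos\theta,\sin\theta)$ and $e^\perp=(-\sin\theta,\cos\theta)$. The oriented line $\{O:O\cdot e^\perp=p\}$ with direction $e$ has coordinates $(\theta,p)$. The area $d\theta\,dp$ does not depend on the origin and is preserved by reflections. A \emph{beam} is a curve in the space of lines. Norms are always taken with an origin at bounded distance from the flight considered.

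A tangent vector $V=(d\theta,dp)$ displaces the line at its point $O$ by
\[
j_O(V)=dp+(O\cdot e)\,d\theta .
\]
We say that $V$ \emph{focuses} where $j$ vanishes. The derivative of $j$ along the line is $j'=d\theta$. With the usual change of sign at each reflection, the mirror equation reads~\cite[Ch.~3]{CM}
\begin{equation}\label{mirror}
j_+=j_-,\qquad j'_+=j'_-+\frac{2K}{\cos\varphi}\,j_- .
\end{equation}
Here $\varphi$ is the angle of incidence. The curvature $K$ is positive for a dispersing mirror and negative for a focusing one.

\section{The deterministic billiard model}\label{sec:model}

Fix $\alpha\in(1,2)$ and put
\[
\beta=\frac{2\alpha}{\alpha-1}>4,\qquad\omega=\beta-2,\qquad\text{so that}\quad\alpha=1+\frac2\omega .
\]
For $z=(x,y)$ and a small $\eta>0$, fixed in Lemma~\ref{saddle}, let
\begin{equation}\label{H}
H(z)=|y|^\beta-|x|^\beta+\eta\sum_\pm\big(|2x\pm y|^\beta-|x\pm2y|^\beta\big).
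\end{equation}
We write $X_h=(h_y,-h_x)$ for the Hamiltonian vector field of $h$.

\subsection{The chains}
Choose finitely many unit vectors, with consecutive ones less than $\pi/2$ apart. They must include $\lceil\beta\rceil+1$ pairwise non-parallel vectors, and the directions $(1,0)$, $(0,1)$, $(2,\pm1)$, $(1,\pm2)$. Insert a long vector on the bisector of each consecutive pair. This gives a star-shaped polygon $v_0=(1,0),v_1,\dots,v_m=v_0$, listed counterclockwise and extended periodically. It turns right at the unit vectors ($i$ even) and left at the long ones. Put
\[
\ell_i=\det(v_i,v_{i+1})>0,\qquad w_i=(v_{i+1}-v_i)/\ell_i .
\]
Since $\det(v_i,w_i)=\det(v_i,w_{i-1})=1$, we have
\begin{equation}\label{polygon}
w_i-w_{i-1}=2\sqrt2\,K_iv_i,
\end{equation}
with $K_i>0$ for even $i$ and $K_i<0$ for odd $i$. Let $R=\max1/|K_i|$.

Take a large integer $k_0$. Draw a staircase $(P_i)_{i\in\Z}$ with $|P_{i+1}-P_i|=\ell_i$ and period $2k_0m$. Its even edges point east. Its odd edges point north in the first half of a period and south in the second half. One period is a translation by a horizontal vector $E_1$.

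Rotate the staircase by $\pi/2$ and translate it generically. This gives a second staircase, with period $E_2$. The translates of the two staircases by the square lattice $\Z E_1+\Z E_2$ are the \emph{chains}, and $\Gamma$ is their union. For large $k_0$:
\begin{itemize}
\item parallel edges are disjoint, and a vertex lies only on its own two edges;
\item there is $L$ such that every segment of length $L$ has a point at distance more than $2R$ from $\Gamma$.
\end{itemize}
The second property follows by compactness. Indeed, $\Gamma/k_0$ lies within $O(1/k_0)$ of a fixed periodic union of zigzag lines which contains no straight line. From now on all choices are periodic.

\subsection{The shape of the mirrors}
At $P_i$ place a curve of curvature $K_i$, oriented so that the chain is a billiard orbit. The angle of incidence is $\pi/4$. By \eqref{mirror} and \eqref{polygon}, the Jacobi fields along the chain are
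\begin{equation}\label{jacobi}
j(P_i)=v_i\cdot z,\qquad j'=w_i\cdot z\ \text{ on }P_iP_{i+1}\qquad(z\in\R^2).
\end{equation}
They are all periodic. On the lines near $P_0P_1$ we use the coordinate $z$, linear in $(\theta,p)$, given by \eqref{jacobi}. The return map $T$ over one period preserves $dx\,dy$, and $DT(0)=I$.

\begin{lem}\label{shape}
The curves can be chosen of class $C^4$, with the focusing ones circular, so that
\begin{equation}\label{T}
T(z)=z+X_H(z)+\mathcal R(z),\qquad D^k\mathcal R(z)=O(|z|^{\beta-k})\quad(k=0,1,2).
\end{equation}
\end{lem}

\begin{proof}
Start with circles. Displace the $i$th curve along its normal by $f(\sigma)$, where $\sigma$ is arc length and $f$ is a multiple of $\sigma^k$ with $k\ge3$. The line $z$ meets this curve at $\sigma=\pm\sqrt2\,v_i\cdot z+O(|z|^2)$. The point of impact moves by $O(|z|^k)$, and the normal turns by $f'(\sigma)+O(|z|^k)$. To leading order, $j$ is therefore unchanged and $j'$ changes by $\pm2f'(\sigma)$. By \eqref{jacobi}, $T$ changes by $X_h+O(|z|^k)$, where $h$ is any multiple we wish of $(v_i\cdot z)^k$.

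Suppose that $T(z)=z+Y(z)+O(|z|^k)$, with $Y$ homogeneous of degree $k-1$. Since $T$ preserves area, $Y=X_h$ for a form $h$ of degree $k$. Such forms are spanned by the $k$th powers of any $k+1$ pairwise independent linear forms. So we can remove $Y$ using only dispersing mirrors. Doing this for $k=3,\dots,\lceil\beta\rceil$ gives an analytic map $z+O(|z|^\beta)$.

Finally, use multiples of $|\sigma|^\beta$ on the six mirrors that correspond to the terms of \eqref{H}. The same computation adds $X_H$. The remainders are smooth functions of $z$, $f(\sigma)$ and $f'(\sigma)$. Since $\beta>4$, their bounds may be differentiated twice.
\end{proof}

Both chains receive congruent mirrors. A chain traversed backwards has the same description with $y$ replaced by $-y$, because $H$ is even in $y$. So it is enough to study one direction.

\subsection{The region occupied by the discs}
Call $O$ and $O'$ \emph{conjugate} if, for some focusing vertex $P_i$, the path $OP_iO'$ obeys the law of reflection on the focusing side, its legs have lengths $s,t\le L+1$, and
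\begin{equation}\label{conj}
\frac1s+\frac1t=\frac{2|K_i|}{\cos\varphi}.
\end{equation}
This is impossible if $s,t>R$. A point has finitely many conjugates. For a given vertex and a given vector $E$, solving \eqref{conj} shows that $O$ and $O+E$ are conjugate for only finitely many $O$.

We choose finitely many special points per cell.
\begin{itemize}
\item A \emph{screen} is placed, off $\Gamma$, on every segment of length at most $L+1$ which joins two vertices and is not an edge.
\item Two \emph{dumps} are placed at every vertex $P_i$. They lie on the continuations beyond $P_i$ of the edges $P_{i+1}P_i$ and $P_{i-1}P_i$, at small distances $s_i$ and $t_i$.
\end{itemize}
Each point is free to move in an interval. We choose them one at a time, screens first, so that no two special points are conjugate. We also require the vectors $v_i-s_iw_i$ and $v_i+t_iw_{i-1}$ of one period to be parallel neither to one another nor to any $v_k$. By \eqref{jacobi}, this means:
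\begin{equation}\label{dumps}
\parbox{0.82\linewidth}{A Jacobi field which enters a chain focused at a dump does not focus at any vertex, nor at any dump through which it may leave.}
\end{equation}

Take the set of points at distance at least $2R$ from $\Gamma$. Remove small open balls around the conjugates of the special points. Then add much smaller closed balls around the special points; these balls are also called screens and dumps. Let $\cD$ be the resulting closed set. If the radii are small enough, then:
\begin{itemize}
\item $\cD$ is disjoint from $\Gamma$ and contains no conjugate pair;
\item \eqref{dumps} holds throughout the dumps;
\item every segment of length $L$ meets the interior of $\cD$.
\end{itemize}

\subsection{The obstacles}
We now choose three small numbers $a\gg\eps\gg r$, in this order.

Trim each mirror to the arc $|\sigma|\le\eps$. The exception is the mirror at $P_0$ (and its copies, one per period), which is trimmed to $|\sigma|\le a\eps$ and called the \emph{stop}. Close each arc from behind by a dispersing circular arc with the same endpoints and a fixed curvature larger than all $|K_i|$. A dispersing mirror becomes a thin convex lens. A focusing mirror becomes a thin crescent, whose focusing side we call its \emph{hollow}.

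The other obstacles are discs of radius $r$.

\begin{lem}\label{forest}
Given $\lambda>0$, for all small $r$ there is a periodic set of centres in $\cD$, at mutual distances at least $900r$, with the following properties. Every segment of length $\lambda$ whose $\lambda$-neighbourhood lies in $\cD$ passes within $r/2$ of a centre. Some three discs are pairwise visible.
\end{lem}

\begin{proof}
Take an almost equilateral lattice of side $d\approx10^4r$ which contains the periods. Use the balls of radius $0.45d$ around its points that lie in $\cD$. In each such ball of one cell, choose a centre uniformly and independently.

The balls of radius $0.44d>\sqrt3d/4$ form a configuration with finite horizon, so each of our segments meets at least $c/r$ of them. The probability that it passes within $r/4$ of no centre is thus at most $e^{-c'/r}$. A union bound over a net of $O(r^{-3})$ segments gives the first property. Three mutually adjacent balls give the second.
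\end{proof}

We take $\lambda$ small in terms of $\cD$. The table $Q$ is the complement of the mirrors and the discs. All free flights have length at most $L$, and a ray which crosses the middle of a screen or a dump hits a disc there.

\begin{rmk}\label{graph}\rm
The graph of mutually visible discs on the torus is connected. Indeed, any two points of $\cD$ in one cell are joined to a common interior point of $\cD$ by segments which avoid the vertices. By compactness, for small $\eps$ and $r$, any two centres are joined to a third centre by segments which avoid the mirrors. After a small perturbation, consecutive discs along these segments see each other.
\end{rmk}

A \emph{step} is the part of a trajectory between consecutive collisions with discs. Let $N$ be its number of reflections in mirrors. A step is a \emph{passage} if one of its flights starts on a mirror and comes within $\eps$ of another mirror.

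Because of the screens, such a flight runs along an edge. Following it in both directions of time, we see that a passage starts in a dump, follows a chain at distance $O(\eps)$ until it misses a mirror, and ends in a dump. Every other step meets at most one mirror. It does so either once, or several times in succession in a hollow.

\section{Main Results}\label{sec:main}

Let $q(t)\in Q\subset\R^2$ be the position of a billiard particle with unit speed. Recall that $Q$ is periodic and has finite horizon. Its obstacles are disjoint and finite in number per cell. Each is a disc or is bounded by two $C^4$ arcs of nonzero curvature.

\begin{thm}\label{main1}
Let $1<\alpha<2$, and let $Q$ be the table of Section~\ref{sec:model}.
\begin{itemize}
\item[(a)] The billiard flow on the quotient torus is ergodic for the Liouville measure.
\item[(b)] For every absolutely continuous initial distribution,
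\[
\frac{q(nt)}{n^{1/\alpha}}\dto\cL(t)
\]
in the $M_1$ topology. The coordinates of $\cL$ are independent copies of a nonzero symmetric $\alpha$-stable L\'evy process, which does not depend on the initial distribution.
\end{itemize}
In particular, $t^{-1/\alpha}q(t)$ converges to a stable law of index $\alpha$.
\end{thm}

\begin{thm}\label{main2}
Under the Liouville probability measure,
\[
ct^{3-\alpha}\le\mathbb E|q(t)-q(0)|^2\le Ct^{3-\alpha}\qquad\text{for all large }t.
\]
\end{thm}

\begin{rmk}\rm
Let $C_v(s)=\mathbb E[\dot q(0)\cdot\dot q(s)]$. The mean square displacement equals $2\int_0^t(t-s)C_v(s)\,ds$, so $\limsup t^{\alpha-1}C_v(t)>0$. Thus the velocity correlations decay no faster than $t^{1-\alpha}$, and the exponent can be arbitrarily close to zero. When $\beta$ is an even integer, for instance when $\alpha=3/2$, all arcs are real analytic.
\end{rmk}

The proof proceeds as follows. Section~\ref{sec:passages} shows that long passages are strongly hyperbolic, and finds the tail of their length. Section~\ref{sec:induced} shows that the return map to the discs is uniformly hyperbolic and exponentially mixing. There the expansion of order $1/r$ outweighs all cutting by the mirrors, which were fixed before $r$. Sections~\ref{sec:poisson} and~\ref{sec:stable} check the two conditions of Proposition~\ref{DR}. Section~\ref{sec:proofs} lifts the limit to the flow.

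\section{Passages along a chain}\label{sec:passages}

\subsection{The degenerate saddle}
For an orbit $z_k=T^kz_0\ne0$, put
\[
\varrho_k=|x_k|+|y_k|,\qquad t_{k,l}=\sum_{k\le i<l}|\log(\varrho_{i+1}/\varrho_i)| .
\]

\begin{lem}\label{saddle}
Let $\eta$ be small. For each large $A$ there is a ball around $0$ in which every orbit segment $z_0,\dots,z_n$ has the following properties.
\begin{itemize}
\item[(a)] The sequence $\varrho_k^{-\omega}$ first increases and then decreases; either part may be empty. Its increments have modulus at most $C$, and at least $c$ except for one increment at the turn.
\item[(b)] The cone $1/A\le dy/dx\le A$ is invariant. For its vectors, $J_{k,l}:=dx_l/dx_k\ge ce^{\omega t_{k,l}}$.
\item[(c)] $\|DT^n(z_0)\|+\|D^2T^n(z_0)\|\le C(n+1)^C$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\xi=x+y$ and $\zeta=x-y$, so that $\varrho=\max(|\xi|,|\zeta|)$. The function $H$ is even in each variable, and $H(y,x)=-H(x,y)$. Hence both diagonals are invariant under $X_H$. Comparison with the case $\eta=0$ gives
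\[
X_H\xi/\xi\asymp\varrho^\omega,\qquad -X_H\zeta/\zeta\asymp\varrho^\omega .
\]

Fix a small $\nu>0$. By \eqref{T}, near $0$ the quantity $\log|\xi|$ increases by an amount $\asymp\varrho^\omega$ at each step where $|\xi|\ge\nu\varrho/2$. Likewise $\log|\zeta|$ decreases where $|\zeta|\ge\nu\varrho/2$. So $|\xi/\zeta|$ crosses $[\nu,1/\nu]$ at most once, monotonically, and $\sum\varrho_k^\omega\le C$ during the crossing. This gives (a).

By (a), $\sum_k\varrho_k^\omega\le C\log(n+2)$. Since $\|DT-I\|\le C\varrho^\omega$, (c) follows.

At $(0,1)$, the second $x$-derivative of the sum in \eqref{H} is $2\beta(\beta-1)(4-2^\omega)<0$. Hence, for small $\eta$, we have $H_{xx}<0<H_{yy}$ away from $0$. In one step the slope $s=dy/dx$ changes by
\[
-H_{xx}-2H_{xy}s-H_{yy}s^2+O(\varrho^{\omega+1}).
\]
This is positive near $s=1/A$ and negative near $s=A$, so the cone is invariant.

Inside the cone, $\log\sqrt{dx\,dy}$ changes in one step by
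\[
\tfrac12(H_{yy}s-H_{xx}/s)+O(\varrho^{\omega+1})\ge\sqrt{-H_{xx}H_{yy}}-C\varrho^{\omega+1}\ge0 .
\]
For $\eta=0$, on the diagonals, $\sqrt{-H_{xx}H_{yy}}=(\omega+1)|X_H\log\varrho|$. So for small $\eta$ and $\nu$, the change is at least $\omega\,t_{k,k+1}$ outside the crossing. The crossing contributes a bounded amount to $t_{k,l}$. This proves (b).
\end{proof}

\subsection{Hyperbolicity of passages}
From here on, $c_0$ and $C_0$ denote positive constants which do not depend on $r$.

\begin{lem}\label{passage}
Consider a beam which leaves a disc, whose tangent vectors $V$ focus within $3r$ of its centre, and whose lines make a passage with $N$ reflections.
\begin{itemize}
\item[(a)] The image $V'$ of $V$ on the last flight satisfies
\begin{equation}\label{first}
|j_O(V')|\ge c_0|V'|\ge c_0^2N^2|V|
\end{equation}
at all points $O$ of the final dump. If any flight comes close to an end of a mirror, the image of $V$ on that flight satisfies \eqref{first} near that mirror, without the factor $N^2$.
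\item[(b)] If the initial beam has bounded length and curvature, so does the final beam. The first two derivatives of initial arc length with respect to final arc length are $O(N^{-2})$.
\item[(c)] There is $N_0$ such that passages with $N>N_0$ come close to the ends of no mirrors but the stops. Their points of impact on the stops move monotonically along the beam.
\end{itemize}
\end{lem}

\begin{proof}
Let $z_1,\dots,z_n$ be the lines of the passage which leave a stop, and let $z_0=T^{-1}z_1$. Then $|z_k|\le C\eps$ and $|x_k|\le Ca\eps$. Choose $c_1$ so that the lines with $|z|<2c_1\eps$ meet the middle halves of all mirrors of the next period, apart from the stop. The constants $C$ and $c_1$ do not depend on $a$ or $\eps$. Call the passage \emph{deep} if $n\ge1$ and $|z_k|<c_1\eps$ for $1\le k\le n$. Otherwise call it \emph{shallow}.

\emph{Shallow passages.} Suppose $|z_k|\ge c_1\eps$ for some $k$. While $|y|\ge c_1\eps/4$, the coordinate $x$ moves monotonically by at least $c\eps^{\omega+1}$ per period. Meanwhile $y$ moves by at most $C\eps^{\omega+1}$ per period. Hence $n\le Ca\eps^{-\omega}+C$ and $DT^k=I+O(a+\eps)$.

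So the derivative along any shallow passage is close to the linear model \eqref{jacobi}, and (a) follows from \eqref{dumps}. Once $a$ and $\eps$ are fixed, $N$ is at most some $N_0$, and (b) follows.

\emph{Deep passages.} Such a passage begins and ends by missing a stop. Hence $\varrho_0\asymp\varrho_n\asymp1$, with constants now depending on $a$ and $\eps$. By Lemma~\ref{saddle}(a),
\begin{equation}\label{profile}
\varrho_k^{-\omega}\asymp1+\min(k,n-k).
\end{equation}

Recall that $v_0=(1,0)$, and that $w_0$ and $w_{-1}$ have second coordinate $1$. The initial vector is close to the kernel of $v_0-s_0w_0$, which has positive slope. It therefore lies in the cone of Lemma~\ref{saddle}, for an $A$ fixed before $a$ and $\eps$. The forms $v_0$ and $v_0+t_0w_{-1}$ do not vanish on that cone. Also $J_{0,n}\ge c_0n^2$, by \eqref{profile} and Lemma~\ref{saddle}(b). Since $N\asymp n$, this proves (a) and (c).

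For (b), note that $\varrho_k^{-1}\le\varrho_l^{-1}e^{t_{k,l}}$, and that $\varrho_k^\omega\le Ct_{k,k+1}$ for all but one $k$. As $\omega>1$,
\begin{equation}\label{sum}
\sum_{k<l}\frac{\varrho_k^{\omega-1}}{J_{k,l}}\le\frac C{\varrho_l}\sum_{k<l}\varrho_k^\omega e^{-(\omega-1)t_{k,l}}\le\frac C{\varrho_l}.
\end{equation}
Write the $k$th beam as $y=\gamma_k(x)$. Since $T$ preserves area and $\|D^2T\|\le C\varrho^{\omega-1}$,
\[
|\gamma_{k+1}''|\le J_{k,k+1}^{-3}|\gamma_k''|+C\varrho_k^{\omega-1}.
\]
By \eqref{sum}, $|\gamma_k''|\le C/\varrho_k$. It follows that $|d\log J_{k,k+1}/dx_k|\le C\varrho_k^{\omega-1}$. A second use of \eqref{sum} gives $|d\log J_{0,n}/dx_n|\le C$, and (b) follows.
\end{proof}

\subsection{The length of a passage}
Let $\Omega$ be the set of lines with $|z|<c_1\eps$ which leave the stop. Long passages correspond exactly to long maximal orbit segments of $T$ in $\Omega$. The lines which stay in $\Omega$ forever, in either direction of time, converge to $0$ by Lemma~\ref{saddle}(a). They form a null set by Poincar\'e recurrence. Let $e_n$ be the area of the set of first points of maximal segments with at least $n$ points.

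\begin{lem}\label{tail}
There is $c_*>0$, depending only on $H$, such that $e_n\sim c_*n^{-\alpha}$.
\end{lem}

\begin{proof}
The set $\Omega_n=\bigcap_{0\le k<n}T^{-k}\Omega$ has area $\sum_{k\ge n}e_k$. Let $\lambda=n^{-1/\omega}$. By Lemma~\ref{saddle}(a), an orbit segment has at most $CD^{-\omega}n+C$ points with $|z|>D\lambda$. For a large fixed $D$, this gives $ne_n\le C\lambda^2$. For general $D$, it then gives
\begin{equation}\label{outer}
\limsup_{n\to\infty}\lambda^{-2}\big|\Omega_n\cap\{|z|>D\lambda\}\big|\le CD^{-\omega}.
\end{equation}

By \eqref{T},
\[
\lambda^{-1}T(\lambda z)=z+n^{-1}X_H(z)+O(\lambda/n)
\]
on compact sets. This is a convergent Euler scheme for the flow of $X_H$. Let $t_*(z)\in(0,\infty]$ be the blow-up time of that flow.

If $t_*(z)>1$, then $\lambda z\in\Omega_n$ for large $n$. If $t_*(z)<1$, the rescaled orbit reaches any given size $D$, moving outwards, within $t_*(z)n$ steps. It leaves $\Omega$ within $CD^{-\omega}n+C$ further steps. So $\lambda z\notin\Omega_n$ for large $n$.

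By homogeneity, $\{t_*=1\}$ is null. Together with \eqref{outer}, this gives
\[
\lambda^{-2}|\Omega_n|\to|\{t_*>1\}|\in(0,\infty).
\]
Thus $\sum_{k\ge n}e_k\sim cn^{1-\alpha}$. Since $e_n$ is monotone, the lemma follows.
\end{proof}

\section{The induced map}\label{sec:induced}

Let $M$ be the space of collisions with discs, modulo periods. We describe a collision by its outgoing line, with the origin at the centre of the disc. The coordinates are $\theta$ and $u=p/r=\cos\psi$, where $0<\psi<\pi$. So $M$ is a finite union of cylinders, and we let $\mu$ be its normalized area. The incoming line has the same $u$ and has direction
\begin{equation}\label{disc}
\theta^-=\theta-2\psi .
\end{equation}

Let $F:M\to M$ be the return map. It preserves $\mu$. The time reversal $\iota(\theta,u)=(\theta^-+\pi,-u)$ satisfies $\iota F\iota=F^{-1}$. Let $\cS$ be the closed set of points whose step is infinite or meets a tangency or a corner. Off $\cS$, the map $F$ is a local $C^2$ diffeomorphism. We mark images under $F$ with the index $1$.

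An \emph{unstable curve} $W$ is a graph $u=\gamma(\theta)$ with $|\gamma'|\le2$ and $|\gamma''|\le B$, over an interval of length $|W|\le\delta$. Let $W_i$ be the components of $W\setminus\cS$. On $W_i$ put
\[
g=|d\theta/d\theta_1|,\qquad\|g\|_i=\sup_{W_i}g+\var_{W_i}g,
\]
where $\var$ denotes total variation.

\begin{prop}\label{props}
For small $r$ there are $B,\delta,C>0$ and $\chi_0\in(0,1)$ such that the following hold for all unstable curves.
\begin{itemize}
\item[(P1)] If $|du|\le2|d\theta|$, then $|du_1|\ge100\max(|d\theta|,|d\theta_1^-|)$, and hence $|du_1|\le\sin\psi_1\,|d\theta_1|$. Any $C^1$ curve with $|du|\le2|d\theta|$ meets $\cS$ in a countable set.
\item[(P2)] Each $FW_i$ is a graph with $|\gamma_1''|\le B$, and $\sum_i\|g\|_i\le1/2$.
\item[(P3)] $\sum_{i:\,N(W_i)=n}(\|g\|_i+|W_i|)\le C(n+1)^{-2}$.
\item[(P4)] For $0<t<1$ there are subarcs $W_i^t\subset W_i$, possibly empty, with $\sum_i|W_i\setminus W_i^t|\le Ct^{\chi_0}$. The $t$-neighbourhood of each $W_i^t$ in $M$ avoids $\cS$, and $\|DF\|+\|D^2F\|\le1/t$ on it.
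\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1: the mirrors.} A vector with $|du|\le2|d\theta|$ focuses within $3r$ of the centre of its disc. We claim that every step with $N\ge1$ satisfies Lemma~\ref{passage}(b), and satisfies \eqref{first} near each disc that its last flight can reach. For passages this has been proved. Two cases remain.

Consider a single reflection, at distance $s$ from the focus. By \eqref{mirror}, at distance $t$ after it we have
\[
j=st\Big(\frac1s+\frac1t+\frac{2K}{\cos\varphi}\Big)d\theta .
\]
Here $s$ and $t$ are bounded above and below, and $\cD$ contains no conjugate pair. By compactness, the bracket has modulus at least $c_0/\cos\varphi$ for small $\eps$ and $r$. This gives \eqref{first}.

For the second derivatives, let $O(\sigma)$ parametrize the mirror, and write the incoming beam as $p=p(\theta)$. The function $O(\sigma)\cdot e^\perp(\theta)-p(\theta)$ has $\theta$-derivative $-s$. So $\theta$ and the outgoing line are functions of $\sigma$ with bounded $C^2$ norm, even at grazing. On the outgoing beam,
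\[
|j|=\cos\varphi\,|d\sigma|,\qquad|j'|=|2K+s^{-1}\cos\varphi|\,|d\sigma| .
\]
Since $K\ne0$, these two coefficients are never both small. Hence $\sigma$ is a uniformly regular parameter, as required.

Now consider $N\ge2$ reflections in a hollow of radius $R'$. Put the origin at its centre and, up to symmetry, write $p=R'\cos\psi$. Then $\psi\le C\eps/N$. The incoming beam is a graph $\theta=h(p)$ with $|h'|\asymp1$. The outgoing direction and the polar angles of the successive intersections with the circle are
\begin{equation}\label{whisper}
\theta'=\theta-2N\psi,\qquad\vartheta_k=\theta+\tfrac\pi2-(2k-1)\psi\quad(0\le k\le N+1).
\end{equation}
Since $d\theta/d\psi=O(\psi)$, we have $|d\theta'/d\psi|\asymp N$ and $|d\vartheta_k/d\psi|\ge1/2$. So the first two derivatives of $p$ with respect to $\theta'$ are $O(N^{-2})$. The outgoing beam focuses within $O(\eps)$ of the mirror, hence away from $\cD$. This proves the claim.

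\emph{Step 2: the final disc.} If $N\ge1$, then \eqref{first} gives
\begin{equation}\label{huge}
|du_1|\ge\frac{c_0}r\max\big(N^2|d\theta|,\ |d\theta_1^-|\big).
\end{equation}
If $N=0$, then $d\theta_1^-=d\theta$ and $du_1=du+\ell\,d\theta/r$, with $\ell\ge898r$. With \eqref{disc}, this proves the inequalities in (P1).

By Step 1, on $W_i$ we can write $\theta_1^-=h(u_1)$ and $\theta=f(u_1)$, with
\[
|h'|\le1/100,\qquad|h''|\le C,\qquad|f'|+|f''|\le C(N+1)^{-2}.
\]
Then $\theta_1=h(\cos\psi_1)+2\psi_1$, and
\begin{equation}\label{g}
g=\frac{|f'|\sin\psi_1}{2-h'\sin\psi_1},\qquad g+\Big|\frac{dg}{d\theta_1}\Big|\le\frac C{(N+1)^2},\qquad|\gamma_1''|\le C .
\end{equation}
These constants depend on $B$. To fix $B$, let $B/2$ be the bound on $|\gamma_1''|$ for straight segments. Since $F$ preserves area, $\gamma''$ contributes exactly $\pm g^3\gamma''$ to $\gamma_1''$. So the bound $B$ is preserved.

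\emph{Step 3: the cuts.} The \emph{margins} of a step are the following numbers:
\begin{itemize}
\item the distances by which its flights clear other obstacles;
\item $\cos\varphi$ at each mirror and at the final disc;
\item the distances from its points of impact to the ends of the mirror arcs;
\item for a flight entering or leaving a hollow, the distance from the arc to the other intersection of that line with the circle.
\end{itemize}
A finite step avoids $\cS$ exactly when all its margins are positive.

The beam does not focus where a small margin is measured. On the first flight this is because it diverges from its disc. On later flights it follows from Step 1, Lemma~\ref{passage}(a) and \eqref{whisper}. Thus, for some $c>0$:
\begin{equation}\label{margin}
\parbox{0.82\linewidth}{Wherever a margin is less than $c$, it is monotone along $W$, with derivative of modulus at least $c$.}
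\end{equation}

In particular, the places where a given obstacle cuts a connected beam are a definite distance apart. So each flight cuts a beam into a bounded number of arcs.

After $N_0$ reflections, the lines that continue form a single subarc at each further reflection, and those that leave form at most two. This follows from Lemma~\ref{passage}(c) along a chain, and from \eqref{whisper} in a hollow. Hence at most $C$ components have $N=n$, for each $n$. Together with \eqref{g}, this proves (P3).

The nested subarcs shrink to at most one point. This argument and \eqref{margin} use only first derivatives, so (P1) is complete.

For (P4), discard the components with $N>\lambda^{-1/2}$ and remove length $\lambda$ from both ends of the others. The total loss is $O(\lambda^{1/2})$. By \eqref{margin}, all margins at the remaining points are at least $c\lambda$. The first two derivatives of each partial step are bounded by a fixed power of $N+1$ and of the inverse margins. Here we use Lemma~\ref{saddle}(c) for passages and \eqref{whisper} for hollows. So (P4) holds with $t=c\lambda^C$.

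\emph{Step 4: the sum in} (P2). By (P3), we can choose $n_0$ so that the components with $N>n_0$ contribute at most $1/10$. The other components are bounded in number.

Now let $\delta\to0$. All beams belonging to these components become uniformly short. By \eqref{g}, their contribution to $\sum\var g$ tends to zero.

Each beam is now much narrower than any obstacle, and each margin vanishes at most once on it. An obstacle which the beam passes can therefore remove an end of it, but not a middle part. So a given list of mirror arcs is followed by at most $C_0$ subarcs of $W$. There are at most $C_0$ such lists for each value of $N$.

Each resulting final beam gives at most one component for each disc. All but one of these components have $\sin\psi_1\to0$, and hence $g\to0$. Indeed, a disc met far from tangency by one line of the beam is met by all its lines, and hides the discs behind it.

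By \eqref{huge} and (P1),
\[
\sum_i\|g\|_i\le\frac1{10}+\frac1{100}+C_0r\sum_{n\ge1}n^{-2}+o(1).
\]
This is less than $1/2$ if first $r$ and then $\delta$ are small.
\end{proof}

\subsection{Standard families}
A \emph{standard pair} is an unstable curve with a real density $\rho(\theta)$ of bounded variation, extended by zero to $\R$. A \emph{family} $\cG$ is a weighted integral of standard pairs. It defines a signed measure, and we write $\cG(\phi)$ for the integral of $\phi$. Put
\[
|\cG|=\int\|\rho\|_1,\qquad\cZ(\cG)=\int\var\rho .
\]
We have $\sup|\rho|\le\var\rho$ and $|\cG|\le\cZ(\cG)$. Horizontal segments give a family $\cG_\mu$ which represents $\mu$.

The family $F\cG$ has density $\rho g$ on $FW_i$, and this density has variation at most $\|g\|_i\var\rho$. We cut the image curves along a grid of mesh $\delta$, and average over the position of the grid. By (P2),
\begin{equation}\label{LY}
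|F\cG|=|\cG|,\qquad\cZ(F\cG)\le\tfrac12\cZ(\cG)+2|\cG|/\delta .
\end{equation}

Call a function \emph{simple} if it is locally constant on $M\setminus\cS$. The bound on $\cZ$ in \eqref{LY} also holds for $F(\phi\cG)$ when $\phi$ is simple and $|\phi|\le1$. The next theorem is proved in the Appendix.

\begin{thm}\label{mixing}
The map $F$ is weakly mixing. There are $C,c>0$ such that, for all families $\cG$ and all bounded simple $\phi$,
\[
|F^n\cG(\phi)-\cG(1)\mu(\phi)|\le Ce^{-cn}\cZ(\cG)\|\phi\|_\infty .
\]
\end{thm}

\section{Convergence to a Poisson process}\label{sec:poisson}

Let $\kappa$ be the vector from the centre of the initial disc of a step to the centre of its final disc. It is simple, and $|\kappa|\le C(N+1)$. Its law is symmetric, since $\kappa\circ\iota\circ F=-\kappa$.

The function $\kappa$ is bounded except on passages. A passage with $n$ reflections at stops has $\kappa=\pm nE_i+O(1)$. By Lemma~\ref{tail}, for a suitable normalization of $\Pi$,
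\begin{equation}\label{RV}
n\,\mu(\kappa/b_n\in\cdot)\to\Pi\quad\text{vaguely},\qquad\mu(|\kappa|>s)\asymp s^{-\alpha}\quad(s\ge1).
\end{equation}

For simple $\phi$, let
\[
[\phi]=\sum_{n\ge0}(n+1)^{-2}\sup_{N=n}|\phi| .
\]
By (P3),
\begin{equation}\label{small}
|\cG(\phi)|+\cZ(F(\phi\cG))\le C[\phi]\,\cZ(\cG).
\end{equation}
Suppose $|\phi_k|\le1$ and $[\phi_k]\le C/s$, where $s\ge1$. Use \eqref{LY} and \eqref{small} for $k\le C\log(2s)$, and Theorem~\ref{mixing} for larger $k$. This gives
\begin{equation}\label{corr}
\sum_{k\ge0}|F^k\cG(\phi_k)-\cG(1)\mu(\phi_k)|\le C\cZ(\cG)\,\frac{\log(2s)}s .
\end{equation}

\begin{prop}\label{poisson}
Under any probability $h\mu$, the point process $\sum_k\delta_{(k/n,\,\kappa\circ F^k/b_n)}$ converges to a Poisson process with intensity $dt\times\Pi$.
\end{prop}

\begin{proof}
By approximation in $L^1$, we may assume that $h$ is Lipschitz. Let $f\ge0$ be bounded and uniformly continuous, and let it vanish for large $t$ and near $\kappa=0$. Put $\phi_k=e^{-f(k/n,\kappa/b_n)}-1$. Then $[\phi_k]\le C/b_n$, and $\phi_k=0$ for $k>Cn$.

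Define $\cG_0=h\cG_\mu$ and $\cG_{k+1}=F((1+\phi_k)\cG_k)$. The Laplace functional of the point process at $f$ is the final value of $c_k=\cG_k(1)$. By \eqref{LY}, $\cZ(\cG_k)\le C$. By \eqref{small},
\[
\cG_k=F^k\cG_0+\sum_{j<k}F^{k-j-1}\cE_j,\qquad\cE_j=F(\phi_j\cG_j),\quad\cZ(\cE_j)\le C/b_n .
\]
Apply \eqref{corr} to $\cG_0$ and to each $\cE_j$. Since $\alpha<2$,
\begin{align*}
\sum_k\big|c_{k+1}-(1+\mu(\phi_k))c_k\big|&=\sum_k|\cG_k(\phi_k)-c_k\mu(\phi_k)|\\
&\le C\Big(1+\frac n{b_n}\Big)\frac{\log(2b_n)}{b_n}\to0 .
\end{align*}
So the Laplace functional equals $\prod_k(1+\mu(\phi_k))+o(1)$. By \eqref{RV}, this tends to $\exp\big(-\int(1-e^{-f})\,dt\,d\Pi\big)$.
\end{proof}

\section{Stable laws}\label{sec:stable}

Write $S_k\phi=\sum_{j<k}\phi\circ F^j$.

\begin{lem}\label{maximal}
Let $\phi$ be the positive or negative part of a coordinate of $\kappa\one_{\{|\kappa|\le s\}}$, where $s\ge1$. Then
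\[
\Big\|\max_{k\le n}|S_k\phi-k\mu(\phi)|\Big\|_2\le C\sqrt{ns^{2-\alpha}}\,\log(2+ns^{-\alpha}).
\]
\end{lem}

\begin{proof}
The right side, summed over $s,s/2,s/4,\dots$, is at most a constant times its first term. So we may restrict $\phi$ to $\{|\kappa|>s/2\}$ when $s\ge2$. Then
\[
[\phi]\le C,\qquad\mu(\phi)\le Cs^{1-\alpha},\qquad\mu(\phi^2)\le Cs^{2-\alpha}.
\]
Apply \eqref{corr} to $F(\phi\cG_\mu)$ and $\phi/s$. It shows that the absolute covariances at positive lags sum to at most $C\log(2s)$. Hence $S_k\phi$ has variance at most $Cks^{2-\alpha}$.

Apply \eqref{RM} at $\lceil ns^{-\alpha}\rceil$ equally spaced times. Since $S_k\phi$ is monotone in $k$, the times in between add at most
\[
C\min(n,s^\alpha)\,\mu(\phi)\le C\sqrt{ns^{2-\alpha}} .\qedhere
\]
\end{proof}

With $s=\lambda b_n$, the bound is $Cb_n\lambda^{1-\alpha/2}\log(2+\lambda^{-\alpha})$. The means of the positive and negative parts cancel by symmetry. So the small values condition of Proposition~\ref{DR} holds under $\mu$, and hence under every absolutely continuous probability. Together with Proposition~\ref{poisson}, this gives
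\begin{equation}\label{J1}
b_n^{-1}S_{\lfloor nt\rfloor}\kappa\dto\cL(t)\qquad\text{in }J_1,\text{ under any probability }h\mu .
\end{equation}

\section{Proofs}\label{sec:proofs}

Let $\tau$ be the duration of a step. Then $c\le\tau\le C(1+|\kappa|)$, so $\bar\tau=\mu(\tau)$ is finite. A trajectory which never meets a disc follows a chain forever, and such trajectories form a null set. Hence the flow on the torus is the suspension of $F$ with roof $\tau$.

During a step, the particle stays within a bounded distance of a point which moves monotonically along the segment between the two centres.

\subsection{Proof of Theorem~\ref{main1}}
Part (a) follows from the ergodicity of $F$.

For (b), note that the first collision with a disc occurs at an almost surely finite time and has an absolutely continuous law. So we may start there.

We compare the graph of $b_n^{-1}q(nt)$ with the completed graph of $b_n^{-1}S_{\lfloor nt/\bar\tau\rfloor}\kappa$. Traverse the $k$th step of the first graph together with the $k$th jump of the second. Wait on the first graph while traversing the horizontal parts of the second.

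On a bounded time interval, the two parametrizations differ by $O(1/b_n)$ in space. In time they differ by at most
\[
n^{-1}\Big(\bar\tau+\max_{k\le Cn}|S_k\tau-k\bar\tau|\Big),
\]
which tends to zero almost surely by the ergodic theorem. By \eqref{J1}, $b_n^{-1}q(nt)$ converges in $M_1$ to $\cL(t/\bar\tau)$. This process has the stated form. \qed

\subsection{Proof of Theorem~\ref{main2}}
By Lemma~\ref{tail}, with probability at least $ct^{1-\alpha}$ the whole interval $[0,t]$ lies in one passage. The displacement is then at least $ct$. This gives the lower bound.

For the upper bound, let $n=\lceil t\rceil$. By stationarity,
\begin{equation}\label{palm}
\mathbb E|q(t)-q(0)|^2=\frac1{n\bar\tau}\int_M\int_0^{S_n\tau}|q(s+t)-q(s)|^2\,ds\,d\mu .
\end{equation}

Split $\kappa$ at $|\kappa|=n$. Use \eqref{RV} for the large part. For the small part, use Lemma~\ref{maximal} and the inequality $(Y-n)_+\le Y^2/n$. For a large constant $C_1$, this gives
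\[
\mu\big((S_n\tau-C_1n)_+\big)\le Cn^{2-\alpha}.
\]
The integrand in \eqref{palm} is at most $t^2$. So the times $s>C_1n$ contribute $O(n^{3-\alpha})$.

For $s\le C_1n$, the integrand is at most
\[
\min\Big(t^2,\ C+C\max_{k\le Cn}|S_k\kappa|^2\Big).
\]
The event that one of these $Cn$ steps has $|\kappa|>n$ has measure $O(n^{1-\alpha})$. Off that event, Lemma~\ref{maximal} applies with $s=n$. So this expression also has mean $O(n^{3-\alpha})$. \qed

\section{Discussion and open problems}

Our tables are finely tuned. Lemma~\ref{shape} imposes finitely many conditions on the jets of the mirrors, and we make no claim about typical tables. The L\'evy walks seen numerically in smooth potentials are attributed to the boundaries of elliptic islands, and their rigorous treatment remains open.

The corners of the mirrors are used to separate the rays which follow a chain from all other rays. We do not know whether Theorem~\ref{main1} can hold for smooth obstacles, or for a smooth periodic potential that is ergodic on an energy level.

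It would also be natural to put a singular observable on these tables. One could then study the competition of~\cite{NST} between heavy tails and slow mixing in physical time, in particular when the singularity lies on a chain.

\section{Appendix}

We prove Theorem~\ref{mixing}.

\subsection{A lemma on vector fields}

\begin{lem}\label{divcurl}
Let $U=[-1,1]^2$ and $U^*=[-2,2]\times[-8,8]$. Suppose that a set $A$ and its complement each fill at least $1/8$ of $U$. Let $X$ and $Y$ be vector fields on $U^*$ with
\[
X_1=\one_A,\quad|X_2|\le2X_1,\qquad\tfrac16\one_{A^c}\le Y_2\le2\cdot\one_{A^c},\quad|Y_1|\le Y_2/100 .
\]
Then the total variations of $\dv X$ and $\dv Y$ inside $U^*$ have sum at least an absolute constant $c>0$.
\end{lem}

\begin{proof}
Otherwise take a sequence for which this sum tends to zero, and pass to weak limits $X$ and $Y$. Along the sequence $\det(X,Y)=0$. The fields are bounded and their divergences are precompact in $H^{-1}_{\rm loc}$. By the div--curl lemma~\cite{Mur}, the determinant passes to the limit.

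The limits are divergence free. So $X=(f_u,-f_\theta)$ and $Y=(-h_u,h_\theta)$, where $f$ and $h$ are Lipschitz and nonconstant on $U$. The map $(f,h)$ has zero Jacobian, so its image is null.

We also have $|f_\theta|\le2f_u$ and $|h_u|\le h_\theta/100$. Therefore $f\ge\max_Uf$ on the top side of $U^*$, and $f\le\min_Uf$ on the bottom side. The same holds for $h$ on the right and left sides. By the Poincar\'e--Miranda theorem, the image of $(f,h)$ contains the rectangle $f(U)\times h(U)$. This is a contradiction.
\end{proof}

\subsection{Weak mixing}
Call $A\subset M$ \emph{rigid} if $\mu(A\triangle F^{n_k}A)\to0$ along some sequence $n_k\to\infty$. Then $A^c$, $\iota A$ and all $F^jA$ are rigid too. We show that a rigid set is a union of cylinders.

Approximate $\one_A$ in $L^1$ by a Lipschitz function $h$ with $0\le h\le1$. For large $k$, the density of $F^{n_k}(h\cG_\mu)$ is close to $\one_A$. By \eqref{LY}, this family has $\cZ\le C$, with $C$ independent of $A$ and $h$.

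To a standard pair attach the vector measure $\rho\,(1,\gamma')\,d\theta$. Its divergence has mass $\var\rho$. Integrate over the family and pass to a weak limit. This gives a field $X$ with
\[
X_1=\one_A,\qquad|\dv X|(M)\le C .
\]
By (P1), it lies in the cone $|d\theta^-|\le|du|/100$.

Do the same for $\iota A^c$, and push the result forward by $\iota$. By \eqref{disc}, this gives a field $Y$ with
\[
\tfrac13\sin\psi\,\one_{A^c}\le Y_2\le\sin\psi\,\one_{A^c},\qquad|Y_1|\le Y_2/100,\qquad|\dv Y|(M)\le C .
\]

Cover a compact part of $M$ by a fine grid of mesh $\lambda$. Let $A_\lambda$ be the union of the squares in which $A$ fills at least half. Around each boundary edge of $A_\lambda$, apply Lemma~\ref{divcurl} to a square of side $2\lambda$, after dividing $Y$ by the value of $\sin\psi$ there. We get
\[
\lambda\sin\psi\le C\big(|\dv X|+|\dv Y|\big)(U^*),
\]
where $U^*$ is the corresponding rectangle. These rectangles have bounded overlap. Sum over the edges and let $\lambda\to0$. It follows that $A$ has locally finite perimeter, and that
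\begin{equation}\label{perimeter}
\int_{\partial^*A}\sin\psi\,d\mathcal H^1\le C\qquad\text{for every rigid }A .
\end{equation}
Here $\partial^*A$ is the essential boundary. By the theorems of De Giorgi and Federer \cite[\S3.5]{AFP}, it is covered by countably many $C^1$ curves, up to a set of zero length.

Suppose that a part of $\partial^*A$ of positive length has tangents with $|du|<2|d\theta|$. By (P1), all but countably many of its points on these curves have regular forward orbits. Its image under $F^j$ lies in $\partial^*F^jA$. On that image,
\[
\sin\psi_j\,|d\theta_j|\ge|du_j|\ge100^j|d\theta| .
\]
For large $j$ this contradicts \eqref{perimeter}.

So $|du|\ge2|d\theta|$ almost everywhere on $\partial^*A$. The same argument for $\iota A$ gives $|du|\ge2|d\theta^-|$. But $|d\theta-d\theta^-|\ge2|du|$ by \eqref{disc}. No nonzero vector satisfies all three inequalities. Hence $\partial^*A$ has zero length, and $A$ is a union of cylinders.

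Now let $f\circ F=\lambda f$ with $f\ne0$. Since $\lambda^{n_k}\to1$ along a subsequence, all sets measurable with respect to $f$ are rigid. So $f$ takes a constant value $f_i$ on the $i$th cylinder. If discs $i$ and $j$ see each other, then $f_j=\lambda f_i$ and $f_i=\lambda f_j$. The visibility graph is connected and contains a triangle, by Remark~\ref{graph} and Lemma~\ref{forest}. Hence $\lambda^2=\lambda^3=1$ and $f$ is constant. Thus $F$ is weakly mixing.

\subsection{Matched curves}
Take two unstable curves $\gamma$ and $\tilde\gamma$ over the same interval, with $|\gamma-\tilde\gamma|\le d\le1$. Give them densities $\rho$ and $-\rho$. A \emph{$d$-dipole} is a weighted integral of such pairs. In computing its $\cZ$ and its mass, we count $\rho$ once. Put $\chi=\chi_0/32$.

\begin{lem}\label{dipole}
If $\cG$ is a $d$-dipole, then $F\cG=\cG'+\cE$ as measures. Here $\cG'$ is a $(d/2)$-dipole which has $|\cG'|\le|\cG|$ and obeys the bound on $\cZ$ in \eqref{LY}. The family $\cE$ satisfies
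\[
\cZ(\cE)\le C\cZ(\cG),\qquad|\cE|\le Cd^{4\chi}\cZ(\cG).
\]
\end{lem}

\begin{proof}
It is enough to treat one pair of curves. If $d$ is not small, or if their interval is shorter than $\sqrt d$, take $\cG'=0$. Otherwise $|\gamma'-\tilde\gamma'|\le C\sqrt d$.

Apply (P4) to $\gamma$ with $t=d^{1/8}$, and let $I_i$ be the interval under $W_i^t$. Put $\gamma_s=\gamma+s(\tilde\gamma-\gamma)$ for $0\le s\le1$. On $I_i$, let $f_s(\theta)$ be the first coordinate of $F(\theta,\gamma_s(\theta))$. Then $|f_s-f_0|\le d/t$.

Let $J_i$ be $f_0(I_i)$ with length $d/t$ removed from each end. The images of all the $\gamma_s$ are graphs over $J_i$. Since $F$ preserves area, their heights vary with $s$ at speed $|\tilde\gamma-\gamma|/|f_s'|\le d/100$.

Let $\cG'$ consist of the images of $\gamma$ and $\tilde\gamma$ over the intervals $J_i$. On both images use the density pushed forward from $\gamma$, with opposite signs. Restriction to an interval does not increase variation. So all the bounds on $\cZ$ follow as in \eqref{LY}.

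It remains to bound $|\cE|$. The part of $\gamma$ outside the sets $f_0^{-1}J_i$ has length at most $Ct^{\chi_0}+d/t$, by (P4) and (P2). On $f_0^{-1}J_i$, the map $h=f_1^{-1}\circ f_0$ satisfies
\[
|h(\theta)-\theta|\le d/t,\qquad|h'-1|\le C\sqrt d/t^2 .
\]
So the unmatched part of $\tilde\gamma$ has length at most $C(t^{\chi_0}+d^{1/4})$. On its matched part, the error in the density is
\[
\sum_i\int_{f_0^{-1}J_i}|\rho-(\rho\circ h)h'|\le Cd^{1/4}\var\rho .
\]
Since $t^{\chi_0}=d^{4\chi}$, the lemma follows.
\end{proof}

\subsection{Exponential equidistribution}
Give a family the cost $\sqrt{|\cG|\,\cZ(\cG)}$, and give a $d$-dipole the cost $d^\chi\cZ(\cG)$. For a measure $\nu$, let $\|\nu\|$ be the infimum of the total cost over all finite decompositions of $\nu$ into families and dipoles.

By (P4), $|\nu(\phi)|\le C\|\nu\|\|\phi\|_\infty$ for simple $\phi$. Put $U_n\nu=F^n\nu-\nu(1)\mu$. Since $U_{n+m}=U_nU_m$, it suffices to show that the $U_n$ are uniformly bounded and that $\|U_n\|\le1/2$ for some $n$.

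Iterating \eqref{LY} and Lemma~\ref{dipole} gives
\begin{equation}\label{atoms}
\|F^n\cG\|\le
\begin{cases}
|\cG|^{1/2}\big(2^{-n}\cZ(\cG)+C|\cG|\big)^{1/2}&\text{for a family},\\[2pt]
C(2^{-n\chi}+d^\chi)\,d^\chi\cZ(\cG)&\text{for a $d$-dipole}.
\end{cases}
\end{equation}
In particular, the $U_n$ are uniformly bounded. We need three more facts.

\emph{(i) The families with $\cZ\le1$ form a totally bounded set.} Take a grid of mesh $\lambda$. Replace each density by its mean on the complete grid intervals under its curve, and by zero elsewhere. The difference has mass $O(\lambda)$ and bounded $\cZ$, so it costs $O(\sqrt\lambda)$.

Next replace each curve over a grid interval by a member of a finite $d$-net. This costs $O(d^\chi/\lambda)$. What remains is a bounded subset of a finite-dimensional space.

\emph{(ii) The measures $h\mu$ with $h$ Lipschitz are dense.} By (i), it is enough to approximate one standard pair. First smooth its density, at small cost. Then average smoothly over the curves $(1-d)\gamma+s$ with $|s|<d$. This changes the measure by a $2d$-dipole.

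\emph{(iii) $\|U_n(h\mu)\|\to0$ for Lipschitz $h$.} We may assume $\mu(h)=0$. By weak mixing, $h\circ F^{-n_k}\to0$ weakly in $L^2$ along some sequence. By (i), we may assume that $F^{n_k}(h\mu)$ is Cauchy for $\|\cdot\|$. By Mazur's lemma, every tail of this sequence has finite convex combinations $f\mu$ with $\|f\|_1$ arbitrarily small.

Let $m$ exceed all the times $n_k$ in such a combination. The families $F^{n_k}(h\,F^{m-n_k}\cG_\mu)$ are all carried by the curves of $F^m\cG_\mu$, and have $\cZ\le C(h)$. Their combination represents $f\mu$ and has mass $\|f\|_1$. Hence $\|f\mu\|\le\sqrt{C(h)\|f\|_1}$. So the Cauchy sequence tends to zero, and uniform boundedness gives (iii).

By (i)--(iii), $U_n\to0$ uniformly on every set where $\cZ$ is bounded.

Finally, consider the families and dipoles of cost one, and fix a large $D$. Suppose a family has $\cZ>D$, or a dipole has $d<1/D$. Then \eqref{atoms} gives $\|U_n\cG\|\le1/2$ for all large $n$. All the others have bounded $\cZ$, so they satisfy the same bound for large $n$. Thus $\|U_n\|\le1/2$ for some $n$, and Theorem~\ref{mixing} follows. \qed

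\begin{thebibliography}{ZDK15}

\bibitem[AFP00]{AFP} L. Ambrosio, N. Fusco and D. Pallara. \emph{Functions of Bounded Variation and Free Discontinuity Problems}. Oxford, 2000.

\bibitem[BG06]{BG} P. B\'alint and S. Gou\"ezel. Limit theorems in the stadium billiard. \emph{Comm. Math. Phys.} 263, 2006.

\bibitem[Bil99]{Bil} P. Billingsley. \emph{Convergence of Probability Measures}, second edition. Wiley, 1999.

\bibitem[BM08]{BM} P. B\'alint and I. Melbourne. Decay of correlations and invariance principles for dispersing billiards with cusps, and related planar billiard flows. \emph{J. Stat. Phys.} 133, 2008.

\bibitem[Ble92]{Ble} P. Bleher. Statistical properties of two-dimensional periodic Lorentz gas with infinite horizon. \emph{J. Stat. Phys.} 66, 1992.

\bibitem[BS81]{BS} L. Bunimovich and Ya. Sinai. Statistical properties of Lorentz gas with periodic configuration of scatterers. \emph{Comm. Math. Phys.} 78, 1981.

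\bibitem[BT20]{BT} H. Bruin and D. Terhesiu. Regular variation and rates of mixing for infinite measure preserving almost Anosov diffeomorphisms. \emph{Ergodic Theory Dynam. Systems} 40, 2020.

\bibitem[Bun79]{Bun} L. Bunimovich. On the ergodic properties of nowhere dispersing billiards. \emph{Comm. Math. Phys.} 65, 1979.

\bibitem[Cal22]{Cal} K. Callis. Absolutely periodic billiard orbits of arbitrarily high order. Preprint, 2022.

\bibitem[CD09]{CD} N. Chernov and D. Dolgopyat. Anomalous current in periodic Lorentz gases with infinite horizon. \emph{Russian Math. Surveys} 64, 2009.

\bibitem[CM06]{CM} N. Chernov and R. Markarian. \emph{Chaotic Billiards}. Amer. Math. Soc., 2006.

\bibitem[DHL14]{DHL} V. Delecroix, P. Hubert and S. Leli\`evre. Diffusion for the periodic wind-tree model. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 47, 2014.

\bibitem[DL08]{DL} M. Demers and C. Liverani. Stability of statistical properties in two-dimensional piecewise hyperbolic maps. \emph{Trans. Amer. Math. Soc.} 360, 2008.

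\bibitem[DR78]{DR} R. Durrett and S. Resnick. Functional limit theorems for dependent variables. \emph{Ann. Probab.} 6, 1978.

\bibitem[Gou04]{Gou} S. Gou\"ezel. Central limit theorem and stable laws for intermittent maps. \emph{Probab. Theory Related Fields} 128, 2004.

\bibitem[GZR87]{GZR} T. Geisel, A. Zacherl and G. Radons. Generic $1/f$ noise in chaotic Hamiltonian dynamics. \emph{Phys. Rev. Lett.} 59, 1987.

\bibitem[JPZ20]{JPZ} P. Jung, F. P\`ene and H.-K. Zhang. Convergence to $\alpha$-stable L\'evy motion for chaotic billiards with several cusps at flat points. \emph{Nonlinearity} 33, 2020.

\bibitem[JZ18]{JZ} P. Jung and H.-K. Zhang. Stable laws for chaotic billiards with cusps at flat points. \emph{Ann. Henri Poincar\'e} 19, 2018.

\bibitem[Kat79]{Kat} A. Katok. Bernoulli diffeomorphisms on surfaces. \emph{Ann. of Math.} 110, 1979.

\bibitem[LPZ26]{LPZ} M. Lenci, F. P\`ene and H.-K. Zhang. Limit theorems for dispersing billiards with infinite cusps. arXiv:2611.13786.

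\bibitem[LW95]{LW} C. Liverani and M. Wojtkowski. Ergodicity in Hamiltonian systems. \emph{Dynamics Reported} 4, 1995.

\bibitem[Mur78]{Mur} F. Murat. Compacit\'e par compensation. \emph{Ann. Scuola Norm. Sup. Pisa} 5, 1978.

\bibitem[MV20]{MV} I. Melbourne and P. Varandas. Convergence to a L\'evy process in the Skorohod $M_1$ and $M_2$ topologies for nonuniformly hyperbolic systems, including billiards with cusps. \emph{Comm. Math. Phys.} 375, 2020.

\bibitem[MZ15]{MZ} I. Melbourne and R. Zweim\"uller. Weak convergence to stable L\'evy processes for nonuniformly hyperbolic dynamical systems. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 51, 2015.

\bibitem[NST26]{NST} M. Nicol, M. Singh and A. T\"or\"ok. Stable laws for heavy-tailed observables on polynomially mixing billiards. arXiv:2604.19317.

\bibitem[Res07]{Res} S. Resnick. \emph{Heavy-Tail Phenomena}. Springer, 2007.

\bibitem[Ryc83]{Ryc} M. Rychlik. Bounded variation and invariant measures. \emph{Studia Math.} 76, 1983.

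\bibitem[SV07]{SV} D. Sz\'asz and T. Varj\'u. Limit laws and recurrence for the planar Lorentz process with infinite horizon. \emph{J. Stat. Phys.} 129, 2007.

\bibitem[SZK93]{SZK} M. Shlesinger, G. Zaslavsky and J. Klafter. Strange kinetics. \emph{Nature} 363, 1993.

\bibitem[Whi02]{Whi} W. Whitt. \emph{Stochastic-Process Limits}. Springer, 2002.

\bibitem[ZDK15]{ZDK} V. Zaburdaev, S. Denisov and J. Klafter. L\'evy walks. \emph{Rev. Mod. Phys.} 87, 2015.

\end{thebibliography}

\end{document}
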